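\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[title]{appendix}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\cG}{\mathcal G}
\newcommand{\cX}{\mathcal X}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\sj}{\mathsf j}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{notation}[theorem]{Notation}

\begin{document}

\title{A quenched Kac--Rice formula for the TAP equations\\ in the mixed $p$-spin models}
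\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Predictions for the typical number of solutions to the Thouless--Anderson--Palmer (TAP) equations assume that the logarithm of this number is self-averaging and can be computed from a regularized Kac--Rice integral. We prove both statements for every finite mixture of $p$-spin interactions, at every temperature and external field. To leading exponential order, a typical sample has as many exact solutions as well-separated approximate solutions. No stability of the solutions is assumed, and the same results hold for all critical points of spherical spin glasses. As an application, we determine the quenched total complexity of every such spherical model in zero field. The proof combines Newton's method with a nonlinear filter that lets the disorder select, among exponentially many approximate solutions, those that become exact.
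\end{abstract}

\section{Introduction}

Thouless, Anderson, and Palmer \cite{TAP} proposed to describe the states of a mean-field spin glass by the solutions to a system of equations for the local magnetizations. Bray and Moore \cite{BM} predicted that at low temperature the number of solutions is exponential in the system size. Its growth rate is called the complexity. At low temperature, the cavity method produces \emph{approximate} solutions: Chen and Tang \cite{CT} proved that the barycenters of the pure states of a generic mixed $p$-spin model satisfy the TAP equations up to a vanishing mean square error. The Kac--Rice formula counts \emph{exact} solutions, but only in expectation, and the expectation may be dominated by rare samples.

Passing between these two descriptions is difficult. The number of exact solutions is a discontinuous function of the disorder, so Gaussian concentration does not apply to it. Also, the Jacobian of the equations may have many small singular values, and then an approximate solution need not be close to an exact one. This paper shows that neither difficulty affects the complexity.

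Fix $h\in\R$ and real numbers $\beta_2,\ldots,\beta_{p_*}$, not all zero, and set $\zeta(s)=\sum_p\beta_p^2s^p$. For $x,y\in\R^N$, write $R(x,y)=N^{-1}\sum_ix_iy_i$ and $\|x\|=R(x,x)^{1/2}$. Given i.i.d.\ standard Gaussian variables $g=(g_{i_1,\ldots,i_p})$, define
\[
H_g(m)=\sum_{p=2}^{p_*}\frac{\beta_p}{N^{(p-1)/2}}\sum_{i_1,\ldots,i_p=1}^Ng_{i_1,\ldots,i_p}m_{i_1}\cdots m_{i_p},
\]
so that $\E H_g(m)H_g(m')=N\zeta(R(m,m'))$. We treat two systems of equations $\Phi_g(x)=0$ together.

\smallskip\noindent{\bf The Ising case.} For $x\in\R^N$, let $m=m(x)=(\tanh x_i)_{i\le N}$, $q=\|m\|^2$, and
\begin{equation}\label{eq:ising}
\Phi_g(x)=\nabla H_g(m)+h\mathbf 1-\zeta''(q)(1-q)m-x.
\end{equation}
The zeros of $\Phi_g$ are the solutions to the TAP equations. We give $x$ the label $\Theta(x)=(q,f)$, where $f$ is the TAP free energy,
\[
f=\frac{H_g(m)}N+hR(m,\mathbf 1)+\frac1N\sum_i\bigl(\log2\cosh x_i-x_im_i\bigr)+\frac{\zeta(1)-\zeta(q)-(1-q)\zeta'(q)}2 .
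\]

\smallskip\noindent{\bf The spherical case.} For $x\ne0$, let $m=m(x)=x/\|x\|$, $q=1$, $\mu=\log\|x\|$, and
\begin{equation}\label{eq:sph}
\Phi_g(x)=\nabla H_g(m)+h\mathbf 1-\mu m.
\end{equation}
The zeros of $\Phi_g$ are in bijection with the critical points of $H_g(m)+h\sum_im_i$ on the sphere $\|m\|=1$, with $\mu$ as Lagrange multiplier. The label is $\Theta(x)=(\mu,\,H_g(m)/N+hR(m,\mathbf 1))$.

\smallskip
A \emph{window} is a closed set $A\subseteq\R^2$. In the Ising case we also require that $q\ge q_0$ on $A$ for some $q_0>0$. We write $A^\eta$ for the closed $\eta$-neighborhood of $A$, with $\eta$ always so small that $A^\eta$ is a window. Call $x$ an \emph{$\eps$-solution} if $\|\Phi_g(x)\|\le\eps$, and let $K_g(x)$ be the Jacobian matrix of $\Phi_g$. We compare three random quantities.
\begin{itemize}
\item $\cN(A)$ is the number of exact solutions with label in $A$.
\item $\cP_{\eps,r}(A)$ is the largest size of a set of $\eps$-solutions with labels in $A$ that is \emph{$r$-separated}, meaning that $\|m(x)-m(x')\|\ge r$ for any two of its elements.
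\item $\cZ_\eps(A)$ is the regularized Kac--Rice integral, with no expectation taken:
\[
\cZ_\eps(A)=\frac1{(2\pi e\eps^2)^{N/2}}\int_{\{\|\Phi_g(x)\|\le\eps,\ \Theta(x)\in A\}}\det\bigl(K_g(x)^TK_g(x)+\sqrt\eps\,I\bigr)^{1/2}dx.
\]
\end{itemize}
Put $\log_+t=\log\max(t,1)$ and $\gamma=1/(2000p_*)$. Our main result holds in both cases.

\begin{theorem}[Quenched Kac--Rice formula]\label{thm:main}
Fix a window $A$ and $\eta>0$. For all sufficiently small $\eps>0$, if $X$ and $Y$ are any two of $\cN$, $\cP_{\eps,\eps^\gamma}$, and $\cZ_\eps$, then
\[
\lim_{N\to\infty}\P\Bigl(\frac1N\log_+X(A)\le\frac1N\log_+Y(A^\eta)+\eta\Bigr)=1.
\]
\end{theorem}

The main content is the case $X=\cP_{\eps,\eps^\gamma}$, $Y=\cN$: exponentially many separated approximate solutions force as many exact ones. Our second result concerns only the complexity of exact solutions,
\[
S_N(A)=\frac1N\log_+\cN(A).
\]

\begin{theorem}[Self-averaging]\label{thm:self}
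Fix a window $A$ and $\eta>0$. For every deterministic sequence $(c_N)$,
\begin{equation}\label{eq:boost}
\P\bigl(S_N(A)\ge c_N\bigr)\ge e^{-o(N)}\quad\Longrightarrow\quad\P\bigl(S_N(A^\eta)\ge c_N-\eta\bigr)\to1.
\end{equation}
Consequently, if $\Sigma_N(A)$ denotes a median of $S_N(A)$, then
\[
\P\bigl(S_N(A^\eta)\ge\Sigma_N(A)-\eta\bigr)\to1\quad\mbox{and}\quad\limsup_{N\to\infty}\frac1N\log\P\bigl(S_N(A)>\Sigma_N(A^\eta)+\eta\bigr)<0.
\]
\end{theorem}

In the spherical case we may take $A=\R^2$. In the Ising case with $h\ne0$, every solution has $q$ bounded away from zero with high probability, since \eqref{eq:ising} gives $\|m-\tanh(h)\mathbf 1\|\le C\|m\|$. In both situations, the complexity of \emph{all} solutions minus a deterministic sequence therefore tends to zero in probability. Moreover, by \eqref{eq:boost}, a second moment estimate that is sharp only to exponential order already yields a statement with high probability. Here is an explicit consequence of our method.

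\begin{corollary}[Quenched total complexity]\label{cor:total}
In the spherical case with $h=0$, the total number of critical points satisfies
\[
\frac1N\log\cN(\R^2)\to\frac12\log\frac{\zeta''(1)}{\zeta'(1)}\quad\mbox{in probability}.
\]
\end{corollary}

We do not evaluate $\Sigma_N(A)$ for a general window, nor do we prove that it converges. Theorem \ref{thm:main} reduces these questions, with no loss, to the same questions for the partition function $\cZ_\eps$. The theorems give no information on the existence of solutions when the complexity is zero.

\subsection{Related works}

{\bf The TAP Equations.} Approximate TAP equations were proved at high temperature by Talagrand \cite{Tal} and Chatterjee \cite{Cha}. At low temperature, equations for the pure states of generic models were obtained by Auffinger--Jagannath \cite{AJ} and by Chen--Tang \cite{CT}. The latter point out that the expected exponential number of solutions had not been established. Pei \cite{Pei} studies TAP states at upper deviations of the free energy.

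\smallskip\noindent{\bf Annealed Complexity.} The expected number of critical points of spherical models was computed by Auffinger--Ben Arous--\v Cern\'y \cite{ABC}, Auffinger--Ben Arous \cite{AB}, and Fyodorov \cite{Fyo}. Kac--Rice computations for Ising TAP functionals appear in Fan--Mei--Montanari \cite{FMM} and Boursier \cite{Bou}. Recent work on annealed complexity includes Chen--Lu--Sen \cite{CLS} on universality and McKenna--Wu \cite{MW} on discrete local optima.

\smallskip\noindent{\bf Quenched Complexity.} The closest results are those of Subag \cite{Sub} and Subag--Zeitouni \cite{SZ}. For the pure spherical model they prove that the number of critical points, divided by its mean, tends to one: at low energies for $p\ge3$, and at the remaining energies for $p\ge32$. Their conclusion is more precise than ours, but it requires the second moment to match the square of the first, and so cannot apply when the quenched and annealed complexities differ. Huang--Sellke \cite{HS} locate all approximate critical points of spherical models in the topologically trivial phase, and construct exponentially many of them outside it. In physics, quenched complexities are computed by replicating the Kac--Rice integral \cite{RBBC,KDK,DL}. Theorem \ref{thm:main} justifies the starting point of this method, though not the replica computation. We know of no earlier proof of self-averaging for general mixtures.

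\smallskip\noindent{\bf Tools.} Our reweighting process is a nonlinear filter of the kind used in Eldan's stochastic localization \cite{Eld}. The use of successive independent portions of randomness to improve a well-spread family of partial solutions is inspired by the spread lemma \cite{FKNP} and its proof by planting \cite{MNSZ}. We also use the eigenvalue estimates of Aizenman--Peled--Schenker--Shamis--Sodin \cite{APSSS}, the entropy bound for drifts of F\"ollmer and Lehec \cite{Leh}, and regularization of determinants in the spirit of Ben Arous--Bourgade--McKenna \cite{BBM}.

\subsection{Organization of the paper}

Section \ref{sec:sketch} fixes notation and outlines the argument. Section \ref{sec:jac} studies the Jacobian. Section \ref{sec:count} bounds the number of exact solutions by the number of approximate ones, and Section \ref{sec:exact}, the core of the paper, proves the converse. The results stated above are deduced in Section \ref{sec:proofs}. One lemma specific to the Ising case is proved in Appendix \ref{app}.

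\section{Proof Sketch}\label{sec:sketch}

\subsection{Notations}

\begin{notation}
We write $|\cdot|$ and $\la\cdot,\cdot\ra$ for the Euclidean norm and inner product, and $\|x\|_a=(N^{-1}\sum_i|x_i|^a)^{1/a}$. For a square matrix $K$, let $k(K,s)$ be the number of singular values that are at most $s$. Equivalently, it is the largest dimension of a subspace on which $|Kv|\le s|v|$. Set $\cD_s(K)=\det(K^TK+s^2I)^{1/2}$.
\end{notation}

\begin{notation}
We view $g=(g^{(p)})_p$ as a vector in the Euclidean space $\mathcal H=\bigoplus_p(\R^N)^{\otimes p}$. Let $[g]=N^{-1/2}\sum_p\|g^{(p)}\|_{\rm inj}$, where $\|\cdot\|_{\rm inj}$ is the injective norm. Then $[g]\le C|g|/\sqrt N$. On $\{\|m\|\le1\}$, both $\nabla H_g$ (in $\|\cdot\|$) and $\nabla^2H_g$ (in operator norm) are bounded by $C[g]$ and are $C[g]$-Lipschitz for $\|\cdot\|$. By a standard net argument, $\E[g]\le C$, and we may fix $C_0\ge 1$ with $\P([g]>C_0)\le e^{-N}$.
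\end{notation}

\begin{notation}
If $[g]\le3C_0$, every $1$-solution satisfies $\|x\|\le C_1$ in the Ising case and $|\mu|\le C_1$ in the spherical case. Let $\cU=\{\|x\|\le C_1+1,\ q\ge q_0/4\}$ and $\cU=\{|\mu|\le C_1+1\}$, respectively. All points considered below lie in $\cU$. In both cases we write
\[
\Phi_g(x)=\nabla H_g(m(x))+a(x),\qquad K_g(x)=\nabla^2H_g(m(x))\nabla m(x)+\nabla a(x).
\]
\end{notation}

\begin{notation}
Constants $C,c>0$ may change from line to line. They depend on $\zeta,h,q_0$, and on $\eta$ once it is fixed, but not on $\eps$ or $N$. Throughout, $r=\eps^\gamma$, $\eps$ is small, and $N$ is large depending on $\eps$. We write $\omega(\eps)$ for any deterministic quantity, independent of $N$, that tends to zero with $\eps$.
\end{notation}

For $m\ne0$, let $M_\perp$ be the compression of a symmetric matrix $M$ to $m^\perp$. We use two Gaussian facts, which one checks by rotating $m$ onto a coordinate axis. First, $\nabla H_g(m)$ has covariance
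\[
\Gamma(m)=\zeta'(q)I+\zeta''(q)mm^T/N,
\]
and $cI\le\Gamma\le CI$ on $\cU$. Second,
\begin{equation}\label{eq:goe}
\nabla^2H_g(m)_\perp=\sqrt{\zeta''(q)}\,W,\qquad W\mbox{ is independent of }\bigl(\nabla H_g(m),\nabla^2H_g(m)m\bigr),
\end{equation}
where $W$ is a GOE matrix on $m^\perp$ with off-diagonal variance $1/N$.

\subsection{Proof sketch of Theorem \ref{thm:main}}

{\bf Step 1: Few soft directions.} Uniformly in $x$, the Jacobian has at most $CsN$ singular values below $s$. We call the corresponding directions soft. It follows that a small ball contributes at most $e^{\omega(\eps)N}$ to the Kac--Rice integral. This gives every inequality in Theorem \ref{thm:main} except the lower bound on $\cN$.

\medskip\noindent{\bf Step 2: Selection.} We start from exponentially many approximate solutions and reveal the last part of the disorder in portions of variance $\delta_{i+1}=\delta_i^{3/2}$. Each portion creates a new error. A Newton step removes this error outside the soft directions. The soft directions are handled by selection. We maintain weights $\nu(j)$ on the approximate solutions such that, for an index $j$ sampled from the final weights, the disorder has a drift $b_j-\bar b$ that cancels the error of the $j$th solution. The unconditional law of the disorder stays exactly Gaussian. The price is a loss of entropy of order $k_i\log(1/\delta_i)$, where $k_i$ is the number of soft directions at step $i$.

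\medskip\noindent{\bf Step 3: Summing the losses.} Infinitely many steps are needed, so $k_i$ must tend to zero fast, and Step 1 is too weak for this. Each portion of disorder adds a GOE matrix to the Hessian, which tends to remove small eigenvalues. The selection could undo this only through the averaged drift $\bar b$, and we arrange for $\bar b$ to be much smaller than the $b_j$. This gives a contraction for $\E k_i$, and the total loss of entropy is at most $\omega(\eps)N$.

\section{The Jacobian}\label{sec:jac}

\subsection{Deterministic estimates}

Write $e=m/|m|$ and $P=I-ee^T$. In the Ising case, let $D=\mathrm{diag}(1-m_i^2)$ and $\alpha(q)=\zeta''(q)(1-q)$. For a symmetric matrix $M$, the matrix $K=M\nabla m(x)+\nabla a(x)$ equals
\begin{equation}\label{eq:K}
\bigl(M-\alpha(q)I-2\alpha'(q)mm^T/N\bigr)D-I\qquad\mbox{or}\qquad\|x\|^{-1}\bigl((M-\mu I)P-ee^T\bigr)
\end{equation}
in the Ising and spherical cases, respectively.

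\begin{lemma}\label{lem:reg}
Let $[g],[g']\le3C_0$, $x,x'\in\cU$, and $d=\|x-x'\|+[g-g']$. If $d\le c$, then:
\begin{itemize}
\item[(a)] $\|K_g(x)\|_\op\le C$, and $\|\Phi\|$-distances and labels satisfy $\|\Phi_g(x)-\Phi_{g'}(x')\|+|\Theta_g(x)-\Theta_{g'}(x')|\le Cd$.
\item[(b)] $\|\Phi_g(x')-\Phi_g(x)-K_g(x)(x'-x)\|\le C\|x'-x\|_4^2$.
\item[(c)] For $t>0$, $|(K_{g'}(x')-K_g(x))v|\le C(t+d)|v|$ whenever $v$ is supported on $\{i:|x_i-x_i'|\le t\}$.
\end{itemize}
Moreover, any two $\eps$-solutions $x,x'\in\cU$ for $g$ satisfy
\begin{equation}\label{eq:xm}
\|x-x'\|\le C\bigl(\|m(x)-m(x')\|+\eps\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Parts (a) and (b) follow from the bounds on $H_g$, since $\tanh$ has two bounded derivatives and $\log\cosh t-t\tanh t$ is Lipschitz. In \eqref{eq:K}, every factor is Lipschitz in operator norm except $D$, whose $i$th entry is a Lipschitz function of $x_i$. This gives (c). For \eqref{eq:xm}, solve \eqref{eq:ising} for its last term $x$, or use $\mu=R(m,\nabla H_g(m)+h\mathbf 1-\Phi_g(x))$ in \eqref{eq:sph}.
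\end{proof}

By (c), $K_{g'}(x')-K_g(x)$ is the sum of a matrix of norm at most $C(t+d)$ and a matrix of rank at most $\#\{i:|x_i-x_i'|>t\}$. Take $t=s^2$. Interlacing, together with the fact that $u\mapsto\log(u^2+s^2)$ is $s^{-1}$-Lipschitz, gives for small $s$
\begin{equation}\label{eq:det}
\bigl|\log\cD_s(K_{g'}(x'))-\log\cD_s(K_g(x))\bigr|\le CsN\qquad\mbox{if }d\le Cs^3.
\end{equation}

The next lemma relates $K$ to the block of the Hessian that appears in \eqref{eq:goe}. In part (ii) it is essential that there is no additive constant.

\begin{lemma}\label{lem:red}
Let $x\in\cU$, let $M$ be symmetric with $\|M\|_\op\le C$, let $K$ be as in \eqref{eq:K}, and let $s$ be small. There are symmetric matrices $A_1=A_1(x)$ and $A_2=A_2(x,Mm,s)$ on $m^\perp$ with the following properties.
\begin{itemize}
\item[(i)] $k(K,s)\le1+k(M_\perp+A_1,Cs)$.
\item[(ii)] $k(K,s)\le k(M_\perp+A_2,Cs)$, provided in the Ising case that $\|K^Tm\|\ge c_1$. Here $C$ and the range of $s$ may depend on $c_1>0$.
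\end{itemize}
\end{lemma}

\begin{proof}
Let $|Kv|\le s|v|$ on a subspace of dimension $k=k(K,s)$. In the spherical case, the $e$-component of $Kv$ gives $|v|\le C|Pv|$, and the other components give $|(M_\perp-\mu I)Pv|\le Cs|Pv|$. So we take $A_1=A_2=-\mu I$.

In the Ising case, $K=JD$ for the symmetric matrix $J=M-D^{-1}-\alpha I-2\alpha'mm^T/N$. By \eqref{eq:K}, $|v|\le C|Dv|$. Hence $|Jw|\le Cs|w|$ on a $k$-dimensional subspace $F$ of vectors $w=Dv$. Restricting to $F\cap m^\perp$ proves (i).

For (ii), let $z=DK^Te/|K^Te|$. Then $|z|+|Jz|\le C$ and $\la e,Jz\ra=|K^Te|\ge c_1$. If $\la e,Je\ra=0$, replace $J$ by $J+see^T$, which affects these bounds and the bound on $F$ only through the constants. For $w\in F$, set
\[
w'=w-\frac{\la e,Jw\ra}{\la e,Jz\ra}z.
\]
Then $Jw'\perp e$ and $|w'-w|+|Jw'|\le Cs|w|$. Since $|\la Jz,w'\ra|=|\la z,Jw'\ra|\le Cs|w|$, we have $|\la e,w'\ra|\le C|Pw'|+Cs|w|$, and so $|Pw'|\ge c|w|$. The Schur complement
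\[
\mathcal S=J_\perp-\frac{(PJe)(PJe)^T}{\la e,Je\ra}
\]
satisfies $\mathcal SPw'=Jw'$, because $Jw'\perp e$. Thus $k(\mathcal S,Cs)\ge k$. Finally, $\mathcal S-M_\perp$ depends only on $x$, $Mm$, and $s$.
\end{proof}

\subsection{Probabilistic estimates}

We use the Minami-type estimate of \cite[Theorem 3]{APSSS}: for a GOE matrix $W$ normalized as in \eqref{eq:goe} and \emph{any} deterministic symmetric matrix $A_0$,
\[
\P\bigl(k(A_0+W,s)\ge n\bigr)\le\frac{(CsN)^n}{n!}\qquad\mbox{for all $s>0$ and $n\ge1$},
\]
with an absolute constant $C$. Summing over $n$ gives
\begin{equation}\label{eq:minami}
\log\E e^{t\,k(A_0+W,s)}\le Ce^tsN,\qquad t\ge0.
\end{equation}

\begin{lemma}\label{lem:unif}
Fix a small $s>0$ and $t\in[1/2,1]$. With probability at least $1-2e^{-N}$ for large $N$, we have $k(K_{tg}(x),s)\le CsN$ for all $x\in\cU$.
\end{lemma}

\begin{proof}
Work on $\{[g]\le C_0\}$. The set $\cU$ has an $s$-net for the supremum norm with at most $(C/s)^N$ points. By Lemma \ref{lem:reg}(c), it suffices to bound $k(K_{tg}(x),Cs)$ on the net. By Lemma \ref{lem:red}(i) and \eqref{eq:goe}, this number is at most $1+k(A_0+W,C's)$ for a deterministic $A_0$. Bound the last term by $\mathrm{tr}\,\varphi(A_0+W)$, where $0\le\varphi\le1$ is $(C/s)$-Lipschitz, equals one on $[-C's,C's]$, and vanishes outside $[-2C's,2C's]$. The trace has mean at most $CsN$ by \eqref{eq:minami}. By Gaussian concentration, it exceeds its mean by $sN$ with probability at most $e^{-cs^4N^2}$. A union bound finishes the proof.
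\end{proof}

The hypothesis of Lemma \ref{lem:red}(ii) is supplied by the following lemma, proved in Appendix \ref{app}.

\begin{lemma}\label{lem:radial}
In the Ising case, let $\Psi_g(x)=K_g(x)^Tm(x)$. Under the assumptions of Lemma \ref{lem:reg}, $\|\Psi_g(x)-\Psi_{g'}(x')\|_1\le Cd$. Moreover, there is $c_2>0$ such that, with probability tending to one, every $c_2$-solution with $q\ge q_0/2$ satisfies $\|\Psi_g(x)\|_1\ge c_2$.
\end{lemma}

\section{Counting in small balls}\label{sec:count}

In this section we prove the following comparisons.

\begin{prop}\label{prop:count}
Fix a window $A$ and $\eta>0$. For all small $\eps$ and large $N$, with probability at least $1-e^{-cN}$,
\[
\cN(A)\le e^{\eta N}\cP_{\eps^2,r}(A^\eps),\qquad\cP_{\eps^2,r}(A)\le e^{\eta N}\cZ_\eps(A^\eta),\qquad\cZ_\eps(A)\le e^{\eta N}\cP_{\eps,r}(A).
\]
\end{prop}

\subsection{A local volume bound}

\begin{lemma}\label{lem:local}
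Let $s=r^{1/4}$. Suppose that $[g]\le C_0$ and that the conclusion of Lemma \ref{lem:unif} holds for $g$ at the scales $s$ and $\sqrt s$. Let $\mathcal B=\{\|x-x_0\|\le Cr\}\subseteq\cU$, let $\tau\ge\eps^4$, and let $P_0$ be an orthogonal projection of corank at most one. Then
\[
\int_{\mathcal B}\frac{e^{-|P_0\Phi_g(x)|^2/(2\tau^2)}}{(2\pi\tau^2)^{N/2}}\,dx\le\frac{e^{\omega(\eps)N}}{\cD_s(K_g(x_0))}.
\]
\end{lemma}

\begin{proof}
Write $K_0=K_g(x_0)$. The ball is covered by the convex sets
\[
\Omega_I=\{x\in\mathcal B:|x_i-x_{0,i}|\le s^2\mbox{ for all }i\notin I\},\qquad|I|\le CrN.
\]
There are at most $e^{\omega(\eps)N}$ of these, so we may fix $I$. Let $U$ consist of the vectors $v$ that vanish on $I$, are orthogonal to the right singular vectors of $K_0$ with singular value at most $s$, and satisfy $P_0K_0v=K_0v$. Its codimension $n$ is at most $CsN$. For $v\in U$ and $x\in\Omega_I$, we have $|K_0v|\ge s|v|$, and Lemma \ref{lem:reg}(c) gives
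\[
|(K_g(x)-K_0)v|\le Cs|K_0v|.
\]
Let $P_1$ be the orthogonal projection onto $K_0U$, so that $|P_0\Phi_g|\ge|P_1\Phi_g|$. On each convex slice $\Omega_I\cap(x+U)$, the last display shows that $P_1\Phi_g$ is injective, with Jacobian at least $(1-Cs)^N$ times the product of the singular values of $K_0|_U$.

Let $s_1\ge\cdots\ge s_N$ be the singular values of $K_0$. By interlacing, this product is at least $\prod_{i>n}\max(s_i,s)$. The ratio $(s_i^2+s^2)^{1/2}/\max(s_i,s)$ is always at most $\sqrt2$, and it is at most $1+s$ except for $C\sqrt sN$ indices. So the product is at least $e^{-C\sqrt sN}\cD_s(K_0)$.

After a change of variables, each slice contributes at most $(2\pi\tau^2)^{-n/2}e^{C\sqrt sN}/\cD_s(K_0)$. The slices are indexed by a Euclidean ball of radius $Cr\sqrt N$ in $U^\perp$, whose volume is at most $e^{Cr^2N}$. Since $\tau^{-n}\le e^{CsN\log(1/\eps)}$ and $s=\eps^{\gamma/4}$, the lemma follows.
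\end{proof}

\subsection{Proof of Proposition \ref{prop:count}}

We work on the events $[g]\le C_0$ and of Lemma \ref{lem:unif}, for the finitely many fields and scales that occur.

\smallskip\noindent{\bf The third inequality.} Take a maximal $r$-separated set of $\eps$-solutions with labels in $A$. By \eqref{eq:xm}, the balls of radius $Cr$ around its points cover the domain of integration of $\cZ_\eps(A)$. Let $s=r^{1/4}$. On the ball around $x_0$, \eqref{eq:det} gives $\cD_{\eps^{1/4}}(K_g(x))\le e^{CsN}\cD_s(K_g(x_0))$. The indicator of $\|\Phi_g\|\le\eps$ is at most $e^{N/2-|\Phi_g|^2/(2\eps^2)}$. By Lemma \ref{lem:local}, each ball contributes at most $e^{\omega(\eps)N}$.

\smallskip\noindent{\bf The second inequality.} Let $x_0$ be an $\eps^2$-solution with label in $A$. Put $K_0=K_g(x_0)$, $s=\eps^{1/4}$, and $\tau=\eps(1-\eps^{1/3})$. Consider $v=\tau(K_0^TK_0+s^2I)^{-1/2}z$ for an independent standard Gaussian vector $z$. With probability at least $1/2$ we have $|\|z\|-1|\le\eps$ and $\|v\|_4\le C\eps/s$. For such $v$, Lemma \ref{lem:reg}(b) gives
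\[
\|\Phi_g(x_0+v)\|\le\eps^2+\tau(1+\eps)+C\eps^{3/2}\le\eps.
\]
The density of $v$ at such points is at most $(2\pi\tau^2)^{-N/2}e^{-(1-\eps)^2N/2}\cD_s(K_0)$. They therefore fill a volume of at least $(2\pi e\eps^2)^{N/2}e^{-\omega(\eps)N}/\cD_s(K_0)$. By \eqref{eq:det}, they contribute at least $e^{-\omega(\eps)N}$ to $\cZ_\eps(A^\eta)$. The sets arising from $r$-separated points $x_0$ are disjoint.

\smallskip\noindent{\bf The first inequality.} Let $\delta=\eps^6$ and write $g=\tilde g+\sqrt\delta g_1$, where $g_1$ is standard Gaussian and independent of $\tilde g$. Choose a maximal $r$-separated set of $C\sqrt\delta$-solutions for $\tilde g$ whose labels lie in $A^{C\sqrt\delta}$. On the event $[g_1]\le C_0$, the balls of radius $Cr$ around these points contain all solutions counted by $\cN(A)$, and there are at most $\cP_{\eps^2,r}(A^\eps)$ balls.

Condition on $\tilde g$ and fix one ball, with center $x_0$ and $m_0=m(x_0)$. Let $P_0$ project onto $m_0^\perp$. The vector $\Phi_g(x)$ is Gaussian with mean $\Phi_{\tilde g}(x)$ and covariance $\delta\Gamma(m(x))$. On the ball,
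\[
(1-Cr)\zeta'(\|m_0\|^2)I\le\Gamma(m(x))\le(1+Cr)\zeta'(\|m_0\|^2)I+Cm_0m_0^T/N.
\]
With $\tau^2=(1+Cr)\delta\zeta'(\|m_0\|^2)$, the density of $\Phi_g(x)$ at zero is thus at most
\[
e^{CrN}(2\pi\tau^2)^{-N/2}e^{-|P_0\Phi_{\tilde g}(x)|^2/(2\tau^2)}.
\]
If $[g_1]\le2C_0$, then \eqref{eq:det} gives $|\det K_g(x)|\le e^{CsN}\cD_s(K_{\tilde g}(x_0))$ with $s=r^{1/4}$. Apply the weighted Kac--Rice formula \cite[Chapter 6]{AW}, with a continuous weight in $[0,1]$ that equals one when $[g_1]\le C_0$ and zero when $[g_1]\ge2C_0$. By Lemma \ref{lem:local}, the conditional expected number of solutions in the ball, on the event $[g_1]\le C_0$, is at most $e^{\omega(\eps)N}$. Sum over the balls and apply Markov's inequality. \qed

\section{From approximate to exact solutions}\label{sec:exact}

This section proves the lower bound on $\cN$.

\begin{prop}\label{prop:exact}
Fix a window $A$ and $\eta>0$, and let $\eps$ be small. If $(c_N)$ is a deterministic sequence with
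\[
\P\bigl(N^{-1}\log_+\cP_{\eps,r}(A)\ge c_N\bigr)\ge\exp(-\eps^{3/2}N)
\]
for all large $N$, then
\[
\liminf_{N\to\infty}\P\bigl(S_N(A^\eta)\ge c_N-\eta\bigr)\ge1-\omega(\eps).
\]
The function $\omega$ does not depend on $(c_N)$, and the statement also holds along subsequences.
\end{prop}

We may assume $c_N\ge\eta$. Set
\[
\delta_1=\sqrt\eps,\qquad\delta_{i+1}=\delta_i^{3/2},\qquad\ell_i=\log(1/\delta_i),\qquad\chi=\delta_1^{1/100},\qquad\Lambda=r^{-2p_*}.
\]
Our choice of $\gamma$ ensures that $\Lambda^4\chi\to0$ as $\eps\to0$. Let $g_0$ be standard Gaussian, and let $B^1,B^2,\ldots$ be independent Brownian motions in $\mathcal H$ on $[0,1]$. Define
\[
g^1=\Bigl(1-\sum_i\delta_i\Bigr)^{1/2}g_0,\qquad g^{i+1}=g^i+\sqrt{\delta_i}B^i_1.
\]
The limit $g^\infty$ is standard Gaussian, and we will construct zeros of $\Phi_{g^\infty}$.

By Gaussian isoperimetry, with probability tending to one $g_0$ lies within Euclidean distance $2\eps^{3/4}\sqrt N$ of the intersection of $\{[g]\le C_0\}$ with the event in the hypothesis. Lemma \ref{lem:reg}(a) then provides an $r$-separated family $(x_j)_{j\in\cX}$ such that
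\begin{equation}\label{eq:start}
|\cX|\ge e^{c_NN},\qquad\|\Phi_{g^1}(x_j)\|\le C\delta_1\le\delta_1^{21/40},\qquad\Theta_{g^1}(x_j)\in A^{C\delta_1}.
\end{equation}
We condition on such a $g_0$ for the rest of the section. After discarding a set of $g_0$ of vanishing probability, we may assume three more things: $[g_0]\le C_0$; in the Ising case, Lemma \ref{lem:radial} holds for $g_0$; and for $1\le i\le6$, Lemma \ref{lem:unif} holds for $g^i$ at scale $\delta_i^{1/20}$ with conditional probability $1-o(1)$.

\subsection{Initial weights}

Write $m_j=m(x_j)$.

\begin{lemma}\label{lem:weights}
There are a vector $\bar m$ with $\|\bar m\|\le1$ and a probability measure $\nu_0$ on $\cX$ such that, with $u_j=m_j-\bar m$:
\begin{itemize}
\item[(i)] $\nu_0(j)\le2e^{2\eta N/5}/|\cX|$ for all $j$;
\item[(ii)] $R(u_j,m_j)\ge r^2/8$ on the support of $\nu_0$;
\item[(iii)] $\bigl\|\sum_j\nu(j)u_ju_j^T\bigr\|_\op\le C\bigl(\KL(\nu|\nu_0)+1\bigr)$ for every probability measure $\nu$ on $\cX$.
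\end{itemize}
\end{lemma}

\begin{proof}
Put $\theta=\eta/10$. Let $\bar m$ maximize $w\mapsto\log\sum_je^{2\theta\la w,m_j\ra}-\theta|w|^2$ over $\R^N$, and let $\nu_*(j)\propto e^{2\theta\la\bar m,m_j\ra}$. The first order condition says that $\bar m$ is the mean of $m_j$ under $\nu_*$. So $\|\bar m\|\le1$ and $\nu_*(j)\le e^{4\theta N}/|\cX|$. Comparing the values at $\bar m$ and $\bar m+v/(2\theta)$ gives
\begin{equation}\label{eq:subg}
\sum_j\nu_*(j)e^{\la v,u_j\ra}\le e^{|v|^2/(4\theta)},\qquad v\in\R^N.
\end{equation}
By separation, at most one $j$ has $\|u_j\|<r/2$. By \eqref{eq:subg}, the indices with $|R(u_j,\bar m)|>r^2/8$ have mass at most $2e^{-\theta r^4N/64}$. Let $\nu_0$ be $\nu_*$ conditioned on the remaining indices. Then $\nu_0\le2\nu_*$, and (i) and (ii) hold.

For a unit vector $w$, take $v=\sqrt\theta zw$ in \eqref{eq:subg} and average over a standard Gaussian $z$. This gives $\sum_j\nu_0(j)e^{\theta\la w,u_j\ra^2/2}\le2\sqrt2$. The entropy inequality now gives (iii).
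\end{proof}

We discard the indices outside the support of $\nu_0$. Fix $p$ with $\beta_p\ne0$. Suppose that $\|m\|\le1$ and $\|m-m_j\|\le r^2/32$, so that $\varrho=R(u_j,m)\ge r^2/16$. Define linear maps $L:\mathcal H\to\R^N$ and $T:\R^N\to\mathcal H$ by
\[
Lg=\nabla H_g(m),\qquad Ty=\Bigl(\frac{u_j}{\sqrt N}\Bigr)^{\otimes(p-1)}\otimes z,\qquad z=\frac1{\beta_p\varrho^{p-1}}\Bigl(y-\frac{p-1}p\frac{R(y,m)}\varrho u_j\Bigr).
\]
Since $H_{Ty}(m')=\beta_pR(u_j,m')^{p-1}\la z,m'\ra$, differentiation gives
\begin{equation}\label{eq:LT}
LT=I,\qquad LL^T=\Gamma(m),\qquad|Ty|\le C\Lambda|y|.
\end{equation}
Moreover, $Ty$ has the form $N^{-1/2}u_j\otimes y'$ with $|y'|\le C\Lambda|y|$. Given one such map $T_j$ for each index and arbitrary vectors $y_j$, the Cauchy--Schwarz inequality and Lemma \ref{lem:weights}(iii) therefore give
\begin{equation}\label{eq:mean}
\Bigl|\sum_j\nu(j)T_jy_j\Bigr|^2\le C\Lambda^2\chi\sum_j\nu(j)|y_j|^2\qquad\mbox{whenever }\KL(\nu|\nu_0)\le\chi N.
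\end{equation}

\subsection{The construction}

We construct weights $\nu$ on $\cX$, a decreasing sequence of sets of \emph{active} indices, and positions $x_j^i$ for the indices active at step $i$. Initially $\nu=\nu_0$, all indices are active, and $x^1_j=x_j$. We will maintain the bound
\begin{equation}\label{eq:ind}
\|\Phi_{g^i}(x_j^i)\|\le\delta_i^{21/40}\qquad\mbox{for active }j.
\end{equation}

Consider step $i$, and write $\delta=\delta_i$ and $B=B^i$. For active $j$, let $\rho_j=\Phi_{g^i}(x_j^i)$ and $K_j=K_{g^i}(x_j^i)$, and let $L_j,T_j$ be the above maps at $m(x_j^i)$. Let $\Pi_j$ be the orthogonal projection onto the left singular vectors of $K_j$ with singular value at most $\delta^{1/20}$. Let $K_j^+$ be the corresponding truncated inverse, so that
\[
K_jK_j^+=I-\Pi_j,\qquad\|K_j^+\|_\op\le\delta^{-1/20}.
\]
Put $\lambda(t)=2/(1-t+\delta)$. Starting from the current weights, we run the following system for $t\in[0,1]$:
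\begin{align}
b_j&=-\lambda T_jY_j,\qquad\bar b=\sum_j\nu_t(j)b_j,\qquad d\nu_t(j)=\nu_t(j)\la b_j-\bar b,dB_t\ra,\label{eq:filter}\\
\tilde B^j_t&=B_t-\int_0^t(b_j-\bar b)\,dt',\qquad Y_j(t)=\frac{\rho_j}{\sqrt\delta}+L_jB_t-(I-\Pi_j)L_j\tilde B^j_t.\label{eq:Y}
\end{align}
For inactive $j$ we set $b_j=0$. This is a finite system of stochastic differential equations with locally Lipschitz coefficients. The weights stay in the simplex, and the coefficients for $(Y_j)$ then grow at most linearly. So there is a unique solution, and $(Y_j)$ has finite second moments.

If $\KL(\nu_t|\nu_0)$ ever reaches $\chi N$, we \emph{stop}: from then on all $b_j$ are zero and all indices are inactive. Let $\sigma\in[0,1]$ be the time for which step $i$ runs before a stop.

At the end of the step, set
\[
v_j=-\sqrt\delta K_j^+L_j\tilde B_1^j,\qquad x_j^{i+1}=x_j^i+v_j.
\]
An active index $j$ remains active if there was no stop and
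\begin{equation}\label{eq:survive}
[B_1]\le\delta^{-1/20},\qquad\|v_j\|_4\le\delta^{2/5},\qquad\|Y_j(1)\|\le\delta^{3/10}.
\end{equation}
For such $j$, \eqref{eq:Y} gives $\rho_j+\sqrt\delta L_jB_1+K_jv_j=\sqrt\delta Y_j(1)$. Hence, by Lemma \ref{lem:reg}(b),
\[
\|\Phi_{g^{i+1}}(x_j^{i+1})\|\le\sqrt\delta\|Y_j(1)\|+C\|v_j\|_4^2+C\sqrt\delta[B_1]\|v_j\|\le C\delta^{4/5}\le\delta_{i+1}^{21/40}.
\]
So \eqref{eq:ind} is preserved. While $j$ is active,
\begin{equation}\label{eq:move}
\|x_j^i-x_j\|+[g^i-g^1]\le C\delta_1^{2/5}.
\end{equation}
The right side is much smaller than $r^2$, so the maps $T_j$ are well defined. In the Ising case, \eqref{eq:move} and Lemma \ref{lem:radial} also give $\|K_j^Tm(x_j^i)\|\ge c_2/2$.

If $j$ is active at every step, then $x_j^i$ converges to a zero of $\Phi_{g^\infty}$ with label in $A^\eta$. By \eqref{eq:move}, different indices give different zeros. It remains to show that many indices are active forever.

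\subsection{The cost of selection}

Along the concatenated time intervals, each weight is a bounded martingale. Let $\nu_\infty$ be the limit. Define a joint law $\Q$ for the Brownian motions and a random index $\sj$ by sampling the Brownian motions from $\P$ and then $\sj$ from $\nu_\infty$. It has three properties.
\begin{itemize}
\item The Brownian motions have the same law under $\Q$ as under $\P$.
\item Given the Brownian motions up to any time, the law of $\sj$ is the current weight vector.
\item Given $\sj$, the process $\tilde B^\sj$ is a Brownian motion in each step. This is Girsanov's theorem, since by \eqref{eq:filter} the weight of $j$ is the stochastic exponential with drift $b_j-\bar b$.
\end{itemize}
We drop the index $\sj$ from the notation. Let $\E_i$ denote expectation under $\Q$ restricted to the event that $\sj$ is active at the start of step $i$. Define
\[
k_i=k\bigl(K_{g^i}(x^i),\delta_i^{1/20}\bigr),\qquad\kappa_i=\E_ik_i,\qquad w_i=N\delta_i^{1/20}+\kappa_i\ell_i.
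\]
By \eqref{eq:LT} and \eqref{eq:Y}, up to time $\sigma$,
\[
dY=-\lambda Y\,dt-L\bar b\,dt+\Pi L\,d\tilde B.
\]
We split $Y=Y^0+Y^1$, where
\[
dY^0=-\lambda Y^0dt+\Pi L\,d\tilde B,\quad Y^0(0)=\rho/\sqrt\delta,\qquad\quad dY^1=-(\lambda Y^1+L\bar b)\,dt,\quad Y^1(0)=0.
\]
The process $Y^0$ is defined on all of $[0,1]$. Put $b^0=-\lambda TY^0$ and $\Delta=-\lambda TY^1-\bar b$. Up to time $\sigma$,
\begin{equation}\label{eq:split}
dB=d\tilde B+b^0dt+\Delta\,dt.
\end{equation}

\begin{lemma}\label{lem:cost}
For every $i$,
\[
\E_i\int_0^\sigma|b|^2dt\le C\Lambda^2w_i,\qquad\E_i\int_0^\sigma|\Delta|^2dt\le C\Lambda^4\chi w_i,\qquad\E_i\bigl[|Y(1)|^2;\mbox{no stop}\bigr]\le C\delta_iw_i.
\]
\end{lemma}

\begin{proof}
Write $y=1-t+\delta$, so that $\lambda=2/y$. The function $F(t)=\E_i|Y^0(t)|^2$ satisfies $F'\le-4F/y+C\kappa_i$, and $F(0)\le N\delta^{1/20}$ by \eqref{eq:ind}. Integrating the resulting inequality for $F/y^4$ gives $F\le N\delta^{1/20}y^4+C\kappa_iy$. Therefore
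\begin{equation}\label{eq:Y0}
\E_i\int_0^1\lambda^2|Y^0|^2dt\le Cw_i,\qquad\E_i|Y^0(1)|^2\le C\delta w_i.
\end{equation}
Next, pathwise,
\[
\frac d{dt}\frac{|Y^1|^2}y=-\frac{3|Y^1|^2}{y^2}-\frac{2\la Y^1,L\bar b\ra}y\le-\frac{2|Y^1|^2}{y^2}+|L\bar b|^2,
\]
and so
\begin{equation}\label{eq:Y1}
\frac{|Y^1(\sigma)|^2}{1-\sigma+\delta}+\frac12\int_0^\sigma\lambda^2|Y^1|^2dt\le C\int_0^\sigma|\bar b|^2dt.
\end{equation}
Let $\mathcal J=\E_i\int_0^\sigma\lambda^2|Y|^2dt$, which is finite. By \eqref{eq:mean} and the second property of $\Q$,
\[
\E_\Q\int_0^\sigma|\bar b|^2dt\le C\Lambda^2\chi\mathcal J.
\]
With \eqref{eq:Y0} and \eqref{eq:Y1}, this gives $\mathcal J\le Cw_i+C\Lambda^2\chi\mathcal J$. Since $\Lambda^2\chi$ is small, $\mathcal J\le Cw_i$. The three claims now follow from \eqref{eq:LT}, \eqref{eq:Y0}, and \eqref{eq:Y1}.
\end{proof}

Given $\sj$ and the preceding steps, $v$ is a centered Gaussian vector with covariance at most $C\delta^{9/10}I$. Hence
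\begin{equation}\label{eq:v}
\E_i\|v\|_4^4\le C\delta_i^{9/5},\qquad\E_i\#\{l:|v_l|>\delta_i^{2/5}\}\le CN\delta_i^{1/10}.
\end{equation}
We also have $\E[B_1]\le C$ and $w_i\le2N\ell_i$. By Markov's inequality,
\begin{equation}\label{eq:kill}
\Q\bigl(\sj\mbox{ is active at step $i$, there is no stop in this step, and \eqref{eq:survive} fails}\bigr)\le C\delta_i^{1/20}.
\end{equation}

\subsection{Disappearance of the soft directions}

Let $n_i=k\bigl(K_{g^{i+1}}(x^{i+1}),\delta_i^{11/20}\bigr)$ if $\sj$ is active at step $i+1$, and $n_i=0$ otherwise.

\begin{lemma}\label{lem:soft}
For every $i$, we have $\E_in_i\le CN\delta_i^{1/40}+C\Lambda^4\chi\kappa_i$.
\end{lemma}

\begin{proof}
Let $L^+=L^T(LL^T)^{-1}$, and let $P_L=I-L^+L$ be the orthogonal projection onto $\ker L$. Let $\cG$ be generated by $\sj$, the preceding steps, and the entire path of $L\tilde B$ in step $i$. Then $v$ and the path $b^0$ are $\cG$-measurable. We may restrict to the $\cG$-measurable event $\|v\|_4\le\delta^{2/5}$. Define
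\[
\xi=P_L\Bigl(\tilde B_1+\int_0^\sigma\Delta\,dt\Bigr),\qquad G=L^+\Bigl((I-\Pi)L\tilde B_1-\frac\rho{\sqrt\delta}\Bigr)+P_L\int_0^1b^0dt+\xi.
\]
Thus $G-\xi$ is $\cG$-measurable.

The process $P_L\tilde B$ is independent of $L\tilde B$, so it remains a Brownian motion when $\cG$ is added to the filtration. A Brownian motion plus an adapted drift $\Delta$ has relative entropy at most $\frac12\E\int|\Delta|^2dt$ with respect to Wiener measure \cite[Proposition 1]{Leh}. Let $\gamma_L$ be the standard Gaussian measure on $\ker L$. By Lemma \ref{lem:cost},
\begin{equation}\label{eq:ent}
\E_i\,\KL\bigl(\mathrm{Law}(\xi\mid\cG)\,\big|\,\gamma_L\bigr)\le C\Lambda^4\chi w_i.
\end{equation}

Write $m=m(x^i)$ and $m'=m(x^{i+1})$. Choose a $\cG$-measurable rotation $O$ that maps $m/|m|$ to $m'/|m'|$ and satisfies $\|O-I\|_\op\le C\delta^{2/5}$. Set
\[
M=\nabla^2H_{g^i}(m')+\sqrt\delta\,O\,\nabla^2H_G(m)\,O^T.
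\]
Suppose that $\sj$ is active at step $i+1$. By \eqref{eq:Y} and \eqref{eq:split}, $B_1=G+L^+Y(1)$. By \eqref{eq:survive}, $[B_1-G]\le C\delta^{3/10}$, and therefore
\[
\|M-\nabla^2H_{g^{i+1}}(m')\|_\op\le C\sqrt\delta\bigl(\delta^{3/10}+\delta^{-1/20}\delta^{2/5}\bigr)\le C\delta^{4/5}.
\]
Apply Lemma \ref{lem:red}(ii) to $M$ at the point $x^{i+1}$. Its hypothesis in the Ising case holds by the remark after \eqref{eq:move}. We obtain
\[
n_i\le n:=k\bigl(M_\perp+A_2,\,C\delta^{11/20}\bigr),
\]
where the compression is to $m'^\perp$, and $A_2$ is a function of $x^{i+1}$ and $Mm'$.

Suppose for a moment that $\xi$ had law $\gamma_L$ given $\cG$. By \eqref{eq:goe}, conditionally on $\cG$ and $Mm'$, the matrix $M_\perp+A_2$ would be a fixed matrix plus $\sqrt{\delta\zeta''(\|m\|^2)}$ times a GOE matrix. After rescaling, \eqref{eq:minami} with $t=\ell_i/40$ gives
\[
\log\int e^{\ell_in/40}d\gamma_L\le CN\delta^{-1/40}\delta^{1/20}=CN\delta^{1/40}.
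\]
For the true law of $\xi$, the entropy inequality and \eqref{eq:ent} now yield
\[
\frac{\ell_i}{40}\E_in_i\le CN\delta^{1/40}+C\Lambda^4\chi\bigl(N\delta^{1/20}+\kappa_i\ell_i\bigr).
\]
This proves the lemma.
\end{proof}

\begin{lemma}\label{lem:sum}
We have $\sum_{i\ge1}w_i\le CN\delta_1^{1/50}$.
\end{lemma}

\begin{proof}
Suppose that $\sj$ is active at step $i+6$. Apply Lemma \ref{lem:reg}(c) to each of the steps $l=i+1,\ldots,i+5$, with $t=\delta_l^{2/5}$. Over these steps the Jacobian changes by a matrix of norm at most $C\delta_{i+1}^{2/5}=C\delta_i^{3/5}$, plus a matrix whose rank is at most the sum of the five counts in \eqref{eq:v}. Since $(3/2)^6>11$,
\[
\delta_{i+6}^{1/20}+C\delta_i^{3/5}\le\delta_i^{11/20}.
\]
Hence $k_{i+6}$ is at most $n_i$ plus that rank. By Lemma \ref{lem:soft} and \eqref{eq:v}, for small $\eps$,
\[
\kappa_{i+6}\le CN\delta_i^{1/40}+\kappa_i/24.
\]
For $i\le6$, our choice of $g_0$ and the first property of $\Q$ give $\kappa_i\le CN\delta_i^{1/20}$. As $\ell_{i+6}\le12\ell_i$, it follows that for every $n$,
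\[
\sum_{i\le n}\kappa_i\ell_i\le CN\delta_1^{1/50}+\frac12\sum_{i\le n}\kappa_i\ell_i.
\]
Rearrange and let $n\to\infty$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:exact}}

By \eqref{eq:filter} and Girsanov's theorem,
\[
\E\,\KL(\nu_\infty|\nu_0)=\E_\Q\log\frac{\nu_\infty(\sj)}{\nu_0(\sj)}=\frac12\sum_i\E_\Q\int_0^\sigma|b_\sj-\bar b|^2dt\le\frac12\sum_i\E_i\int_0^\sigma|b|^2dt.
\]
The last step bounds a variance under the current weights by a second moment. By Lemmas \ref{lem:cost} and \ref{lem:sum}, the right side is at most $C\Lambda^2\chi^2N$. A stop forces $\KL(\nu_\infty|\nu_0)=\chi N$, so it occurs with probability at most $C\Lambda^2\chi=\omega(\eps)$.

Let $\cX_\infty$ be the set of indices that are active forever. Summing \eqref{eq:kill} over $i$, we get
\[
\E\,\nu_\infty(\cX_\infty)=\Q(\sj\in\cX_\infty)\ge1-\omega(\eps).
\]
Thus $\nu_\infty(\cX_\infty)\ge1/2$ with probability at least $1-\omega(\eps)$. On this event,
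\[
\chi N\ge\KL(\nu_\infty|\nu_0)\ge\frac12\log\frac1{\nu_0(\cX_\infty)}-\log2.
\]
By Lemma \ref{lem:weights}(i) and \eqref{eq:start},
\[
|\cX_\infty|\ge\tfrac18e^{-2\chi N-2\eta N/5}|\cX|\ge e^{(c_N-\eta)N}.
\]
Each index in $\cX_\infty$ yields a different zero of $\Phi_{g^\infty}$ with label in $A^\eta$. \qed

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:self}}

Assume the left side of \eqref{eq:boost}. By the first inequality in Proposition \ref{prop:count}, for every small $\eps$,
\[
\P\bigl(N^{-1}\log_+\cP_{\eps,r}(A^{\eta/2})\ge c_N-\eta/2\bigr)\ge e^{-o(N)}-e^{-cN}\ge\exp(-\eps^{3/2}N)
\]
when $N$ is large. Proposition \ref{prop:exact} then gives
\[
\liminf_{N\to\infty}\P\bigl(S_N(A^\eta)\ge c_N-\eta\bigr)\ge1-\omega(\eps).
\]
The left side does not depend on $\eps$, so \eqref{eq:boost} follows. The same argument works along subsequences.

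Taking $c_N=\Sigma_N(A)$ gives the first consequence. If the second failed, then along a subsequence the event $S_N(A)\ge\Sigma_N(A^\eta)+\eta$ would have probability at least $e^{-o(N)}$. By \eqref{eq:boost} with $\eta/2$, we would have $S_N(A^\eta)\ge\Sigma_N(A^\eta)+\eta/2$ with probability tending to one. This contradicts the definition of a median. \qed

\subsection{Proof of Theorem \ref{thm:main}}

Up to arbitrarily small enlargements of the window and errors in the exponent, Proposition \ref{prop:count} bounds $\cN$ by $\cZ_\eps$ and $\cZ_\eps$ by $\cP_{\eps,r}$. It remains to bound $\cP_{\eps,r}$ by $\cN$.

The variable $X_N=N^{-1}\log_+\cP_{\eps,r}(A)$ takes finitely many values. Let $c_N$ be the largest of them with $\P(X_N\ge c_N)\ge1/N$. Then $\P(X_N>c_N)<1/N$. For small $\eps$, Proposition \ref{prop:exact} gives
\[
\P\bigl(S_N(A^{\eta/2})\ge c_N-\eta/2\bigr)\ge1/2
\]
for large $N$. By Theorem \ref{thm:self}, $S_N(A^\eta)\ge c_N-\eta$ with probability tending to one. Hence $X_N\le S_N(A^\eta)+\eta$ with probability tending to one. \qed

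\subsection{Proof of Corollary \ref{cor:total}}

Let $\Sigma=\frac12\log(\zeta''(1)/\zeta'(1))$. It is known that $N^{-1}\log\E\cN(\R^2)\to\Sigma$ \cite{ABC,AB,Fyo}. Markov's inequality gives the upper bound.

For the lower bound, let $\eps'=\eps-\eps^2$, and let $X$ be the surface measure of $\{m:\|m\|=1,\ \|\nabla H_g(m)\|\le\eps'\}$. For $m$ in this set and $|\mu|\le\eps^2$, the point $x=e^\mu m$ is an $\eps$-solution. By \eqref{eq:K}, $K_g(x)$ differs from $P\nabla^2H_g(m)P$ by a matrix of bounded rank and a matrix of norm $C\eps^2$. The semicircle law of variance $\zeta''(1)$ integrates $\log|t|$ to $\frac12\log(\zeta''(1)/e)$. Gaussian concentration and a net, as in Lemma \ref{lem:unif}, show that with probability at least $1-2e^{-N}$,
\[
\cD_{\eps^{1/4}}(K_g(x))\ge\bigl(\zeta''(1)/e\bigr)^{N/2}e^{-\omega(\eps)N}
\]
for all these $x$. On this event, polar coordinates give
\begin{equation}\label{eq:ZX}
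\cZ_\eps(\R^2)\ge(2\pi e\eps^2)^{-N/2}\bigl(\zeta''(1)/e\bigr)^{N/2}e^{-\omega(\eps)N}X.
\end{equation}

Define
\[
Q=(2\pi e)^{N/2}(2\pi e\eps'^2)^{N/2}(2\pi\zeta'(1))^{-N/2}.
\]
Up to subexponential factors, these three terms are the area of the sphere, the volume of the ball $\|y\|\le\eps'$, and the density of $\nabla H_g(m)$ at zero. So $\E X\ge Qe^{-C\eps^2N}$.

For the second moment, take $m,m'$ with overlap $t$ and project both gradients onto the orthogonal complement of $\mathrm{span}(m,m')$. This gives $N-2$ independent Gaussian pairs with variance $\zeta'(1)$ and correlation $\zeta'(t)/\zeta'(1)$, which is at most $|t|$ in absolute value. Their joint density is therefore at most $(2\pi\zeta'(1))^{-(N-2)}(1-t^2)^{-(N-2)/2}$. The overlap of two uniform points has density at most $C\sqrt N(1-t^2)^{(N-3)/2}$. Hence $\E X^2\le Q^2e^{o(N)}$.

By the Paley--Zygmund inequality and \eqref{eq:ZX}, $\cZ_\eps(\R^2)\ge e^{(\Sigma-\omega(\eps))N}$ with probability at least $e^{-C\eps^2N}$. By the third inequality in Proposition \ref{prop:count}, the hypothesis of Proposition \ref{prop:exact} holds with $c_N=\Sigma-2\eta$ for small $\eps$. Letting $\eps\to0$ shows that $S_N(\R^2)\ge\Sigma-3\eta$ with probability tending to one. Since there are always at least two critical points, $\log_+$ may be replaced by $\log$. \qed

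\begin{appendices}

\section{Proof of Lemma \ref{lem:radial}}\label{app}

By \eqref{eq:K},
\[
\Psi_g(x)=D\bigl(\nabla^2H_g(m)m-(\alpha+2q\alpha')m\bigr)-m.
\]
The vector in parentheses is bounded and Lipschitz in $\|\cdot\|$, and the diagonal of $D$ is Lipschitz in $\|\cdot\|$. The Cauchy--Schwarz inequality gives the first claim.

For the second, let $t>0$ be small. Suppose that $[g]\le C_0$ and that some $t$-solution with $q\ge q_0/2$ has $\|\Psi_g\|_1\le t$. Then the set
\[
\mathcal V=\{x\in\cU:\|\Phi_g(x)\|\le Ct,\ \|\Psi_g(x)\|_1\le Ct\}
\]
contains a $\|\cdot\|$-ball of radius $t$, and so has volume at least $t^N$. By Markov's inequality, it suffices to prove that
\begin{equation}\label{eq:vol}
\E\,\mathrm{vol}(\mathcal V)\le(t\,\omega(t))^N,\qquad\mbox{where $\omega(t)\to0$ as $t\to0$}.
\end{equation}
Note that $\mathrm{vol}(\cU)\le C^N$, and that $\P(\|\Phi_g(x)\|\le Ct)\le(C't)^N$ for each $x\in\cU$. Also, each $x\in\cU$ has at least $3N/4$ coordinates with $|x_i|\le2(C_1+1)$.

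\smallskip\noindent{\bf Case I: at least two of the $\beta_p$ are nonzero.} Let $H_p$ be the $p$-spin part of $H_g$. Then
\[
\nabla H_g(m)=\sum_p\nabla H_p(m),\qquad\nabla^2H_g(m)m=\sum_p(p-1)\nabla H_p(m).
\]
The summands are independent and $q\ge q_0/4$, so the joint covariance of these two vectors is at least $cI$. On the coordinates where $x_i$ is bounded, we have $D_{ii}\ge c$. Thus the condition $\|\Psi_g(x)\|_1\le Ct$ confines $\lceil N/2\rceil$ specified coordinates of the second vector to an $\ell^1$-ball of volume at most $(C't)^{N/2}$. Hence $\P(x\in\mathcal V)\le(C't)^{3N/2}$, which gives \eqref{eq:vol}.

\smallskip\noindent{\bf Case II: the model is pure of degree $p$.} Now
\[
\nabla^2H_g(m)m=(p-1)\nabla H_g(m)=(p-1)\bigl(\Phi_g(x)+x-h\mathbf 1+\alpha m\bigr).
\]
So $\Psi_g(x)_i=(p-1)D_{ii}\Phi_g(x)_i+\psi_\theta(x_i)$, where $\theta=(p-2)\alpha-2q\alpha'$ is bounded and
\[
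\psi_\theta(y)=(1-\tanh^2y)\bigl((p-1)(y-h)+\theta\tanh y\bigr)-\tanh y.
\]
If $x\in\mathcal V$, then for some $\theta$ in a fixed $t$-net of the range of $\theta$, at least $N/2$ coordinates of $x$ lie in
\[
E_{\theta,t}=\{y:|y|\le2(C_1+1),\ |\psi_\theta(y)|\le C't\}.
\]
Each $\psi_\theta$ is real analytic and tends to $-1$ at $+\infty$, so its zeros are isolated. By compactness in $\theta$, the Lebesgue measure of $E_{\theta,t}$ tends to zero with $t$, uniformly in $\theta$. Thus $\mathcal V$ lies in a deterministic set of volume at most $\omega(t)^N$ for large $N$. Integrating the bound $\P(\|\Phi_g(x)\|\le Ct)\le(C't)^N$ over this set gives \eqref{eq:vol}. \qed

\end{appendices}

\end{document}
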